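\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\e}{\mathfrak e}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\M}{\mathfrak M}
\newcommand{\OO}{\mathcal O}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\un}{\underline n}
\newcommand{\uo}{\underline 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
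\begin{document}
\title{Maximal subalgebras of classical Lie algebras over fields of prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple algebraic group in very good characteristic $p$, and let $\g=\Lie(G)$. For exceptional $G$, Premet and Stewart determined the maximal subalgebras of $\g$ that do not come from subgroups of $G$. We extend their classification to all simple $G$ when $p>5$, and prove a reduction theorem valid for $p>3$. We also answer their question about the number of conjugacy classes of maximal subalgebras. It is finite in type ${\rm A}$, but can be infinite in each of the types ${\rm B}$, ${\rm C}$ and ${\rm D}$. For $p>5$ the smallest natural module for which it is infinite has dimension $2p^4-2$.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>3$, and $G$ is a simple algebraic $k$-group for which $p$ is very good. The Lie algebra $\g=\Lie(G)$ is then simple. Call a maximal subalgebra of $\g$ {\it algebraic} if it is the Lie algebra of a maximal connected subgroup of $G$.

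Building on \cite{HS} and \cite{P17}, Premet and Stewart \cite{PS} proved that for exceptional $G$ the non-algebraic maximal subalgebras are certain Witt algebras and, in type ${\rm E}_7$, two exotic semidirect products. In particular $\g$ has finitely many conjugacy classes of maximal subalgebras. They asked whether this finiteness holds for the classical types, and pointed to the continuous families of filtered Hamiltonian algebras as the difficulty. For classical types, the non-semisimple maximal subalgebras were studied by Ten \cite{Ten}.

The goal of this paper is to remove the hypothesis that $G$ is exceptional. So from now on $\g=\g(V)$ is one of the simple algebras $\sll(V)$ with $p\nmid\dim V$, $\spp(V)$, or $\so(V)$.

We write $\OO(m;\un)$ for the divided power algebra, $W(m;\un)$ for the Witt algebra, and $\Om$ for the de Rham complex of $\OO(m;\un)$. Let $V_0$ be a nonzero orthogonal or symplectic space, and let $c\ge1$. Give $V=V_0\otimes\OO(c;\uo)$ the form $(v\otimes f,w\otimes g)=(v,w)\int fg$, where $\int$ is the coefficient of the top monomial. Letting $D\in W(c;\uo)$ act as $1\otimes(D+\frac12{\rm div}\,D)$, we obtain a subalgebra
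$$\e(V_0,c)=\big(\g(V_0)\otimes\OO(c;\uo)\big)\rtimes W(c;\uo)$$
of $\g(V)$. Borrowing the term from \cite{PS}, we call it an {\it exotic semidirect product}. We allow $\dim V_0=1$, when it is just $W(c;\uo)$.

Let $S$ be a simple Lie algebra of Cartan or Melikyan type, and let $S_p$ be its $p$-envelope in $\Der S$. We call a restricted $S_p$-module {\it coinduced} if it is coinduced from a restricted module for the normaliser in $S_p$ of the standard maximal subalgebra of $S$.

\begin{theorem}\label{T1}
Let $p>3$, and let $\m$ be a maximal subalgebra of $\g=\g(V)$. Then one of the following holds:
\begin{itemize}
\item[(i)] $\m$ is algebraic;
\item[(ii)] $\g\ne\sll(V)$ and $\m$ is an exotic semidirect product;
\item[(iii)] $\m=\n_\g(S)$, where $S$ is simple of Cartan or Melikyan type, and $V$ is an irreducible restricted $S_p$-module which is not coinduced.
\end{itemize}
\end{theorem}

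For $p>5$ we decide exactly which of the subalgebras in (ii) and (iii) are maximal. If $S$ is of Cartan type, acting on $\OO=\OO(m;\un)$, we say that a nontrivial irreducible module $V$ is of {\it function type} if $V$ or $V^*$ is a composition factor of $\OO$.

\begin{theorem}\label{T2}
Let $p>5$. The non-algebraic maximal subalgebras of $\g=\g(V)$ are precisely the following.
\begin{itemize}
\item[(i)] The exotic semidirect products $\e(V_0,c)$, except when $V_0$ is orthogonal of dimension $2$, or $p=\dim V=7$.
\item[(ii)] The normalisers $\n_\g(S)$, where $S\subset\g$, the pair $(S,V)$ is in the list below, and $V$ is not self-dual if $\g=\sll(V)$.
\end{itemize}
\begin{itemize}
\item[(1)] $S=W(N;\uo)$ with $N\ge2$, and $V$ is $\OO/k$ or its dual. Here $\g=\sll_{p^N-1}$.
\item[(2)] $S=W(1;N)$ and $V=\OO/k$. Here $\g=\spp_{p^N-1}$.
\item[(3)] $S$ is the simple algebra attached to a volume form with coefficients in $\OO=\OO(N;\uo)$, where $N\ge2$, and $V$ is the nontrivial composition factor of $\OO$. Here $\g=\so_{p^N-2}$ or $\so_{p^N-1}$.
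\item[(4)] $S=W(m;\un)$ and $V=d\Om^{i-1}$, where $2\le i\le m-1$.
\item[(5)] $S$ is any filtered Hamiltonian algebra in $2r\ge4$ variables, and $V$ is the module $V(U)$ of \S\ref{ham}, where $U$ has highest weight $\varpi_i$ with $2\le i\le r$.
\item[(6)] $S$ is a contact algebra, and $V$ is a nontrivial irreducible restricted $S_p$-module which is neither coinduced nor of function type.
\end{itemize}
\end{theorem}

The modules in (6) are finite in number for each $S$. Their highest weights are among the exceptional weights found by Holmes \cite{Hol} and Hu \cite{Hu}; our proofs do not use that list. Together with \cite{PS}, Theorem~\ref{T2} determines the non-algebraic maximal subalgebras for every simple $G$ in very good characteristic $p>5$.

\begin{theorem}\label{T3}
\begin{itemize}
\item[(i)] If $p>3$ and $p\nmid\dim V$, then $\sll(V)$ has finitely many conjugacy classes of maximal subalgebras.
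\item[(ii)] If $p>5$, then each of
$$\so_{5p^6-10},\qquad\spp_{2p^4-2},\qquad\so_{5p^6-5},$$
of types ${\rm B}$, ${\rm C}$ and ${\rm D}$ respectively, has infinitely many pairwise non-isomorphic maximal subalgebras.
\item[(iii)] If $p>5$ and $\dim V<2p^4-2$, then $\g(V)$ has finitely many conjugacy classes of maximal subalgebras.
\end{itemize}
\end{theorem}

Theorem~\ref{T1} is modelled on the theorems of Dynkin, Aschbacher and Liebeck--Seitz for classical groups; see \cite{LS}. Its proof rests on Block's theorem and on the Block--Wilson--Strade--Premet classification of simple Lie algebras. For graded algebras the module theory of Section~\ref{modules} goes back to Shen \cite{Shen}, Holmes and Hu. Two non-graded Hamiltonian algebras in two variables were treated in \cite{FSW} and \cite{Gue}. To handle all Hamiltonian algebras we use Brylinski's codifferential \cite{Bry}. The second order operator that results is the one in the symplectic complex studied by Tseng and Yau \cite{TY}. Excluding classical overalgebras by means of elements of small rank follows a method familiar for groups; see \cite{GS}. Overalgebras of Cartan type are excluded by comparing the number of steps in which the two algebras generate $V$ from a subspace.

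We end the introduction with what is not proved here. For $p=5$ we do not decide which subalgebras in Theorem~\ref{T1}(ii) and (iii) are maximal: several of our estimates need $p\ge7$, and the Melikyan algebras intervene. We do not treat $\sll(V)$ with $p\mid\dim V$, or bad characteristic. For the algebraic case we rely on the known theory of maximal connected subgroups \cite{Sei}, and we do not claim that each of them has a maximal Lie algebra.

\section{Preliminaries}

\subsection{Coinduced modules}\label{coind}
Modules for restricted Lie algebras are assumed to be restricted and finite dimensional. Let $L$ be a restricted Lie algebra, and let $u_j(L)\subseteq u(L)$ be the span of the products of at most $j$ elements of $L$. Let $H$ be a restricted subalgebra of codimension $c$. For an $H$-module $U$ put $\Coind U={\rm Hom}_{u(H)}(u(L),U)$, with its evaluation map $\ev\colon\Coind U\to U$.

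The algebra $\OO=\Coind k$ is isomorphic to $\OO(c;\uo)$; we write $\M$ for its maximal ideal. The action of $L$ on $\OO$ is {\it transitive}, that is, it preserves no nonzero proper ideal. The following facts are standard; see \cite[Chapters~2 and~3]{Str}.
\begin{itemize}
\item[(I1)] $\Coind U$ is a free $\OO$-module, and $x(fv)=x(f)v+fx(v)$ for $x\in L$. Conversely, let $L$ act transitively on $\OO(c;\uo)$ through a restricted homomorphism. Then the stabiliser $H$ of $\M$ has codimension $c$, and $\OO(c;\uo)=\Coind k$. For any $L$-module $M$ with a compatible $\OO$-module structure, the natural map $M\to\Coind(M/\M M)$ is an $\OO$-linear isomorphism. In particular, duals of coinduced modules are coinduced.
\item[(I2)] $\M^j\Coind U=\{v:\ev(u_{j-1}(L)v)=0\}$. The {\it top layer} $\M^{c(p-1)}\Coind U$ is a twist of $U$ by a character, and it generates $\Coind U$.
\item[(I3)] An irreducible $L$-module embeds in $\Coind U$ for each of its nonzero $H$-quotients $U$.
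\end{itemize}

\subsection{Lie algebras of Cartan type}\label{cartan}
Every simple Lie algebra over $k$ is classical, of Cartan type, or (for $p=5$) of Melikyan type. We recall what we need from \cite{Str}, in particular Chapters 4, 6 and 7 of Volume~I, and from \cite{Sk}.

Let $\OO=\OO(m;\un)$, and put
$$N=\textstyle\sum n_i,\qquad\nu=N(p-1),\qquad\ell=\lfloor m/2\rfloor,\qquad\tau=(p^{n_1}-1,\dots,p^{n_m}-1).$$
As an algebra, $\OO\cong\OO(N;\uo)$. Let $\widehat\OO$ be the completed divided power algebra in $m$ variables, with de Rham complex $\widehat\Om$. The cohomology of $\Om$ is the exterior algebra on the classes of the $x_i^{(\tau_i)}dx_i$. Hence
\begin{equation}\label{dimB}
\dim d\Om^{i-1}=\binom{m-1}{i-1}(p^N-1).
\end{equation}

A simple algebra $S$ of Cartan type is one of the following:
\begin{itemize}
\item the graded algebra $W(m;\un)$;
\item the graded contact algebra $K(m;\un)^{(1)}$, where $m=2r+1$;
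\item the last derived algebra of the annihilator in $W(m;\un)$ of a volume form ({\it special} type, $m\ge3$) or of a symplectic form ({\it Hamiltonian} type, $m=2r$).
\end{itemize}
In the last case the form $\omega$ lies in $u\Om$ for a unit $u\in\widehat\OO$ with $u^{-1}du\in\Om^1$, and it takes the standard shape in suitable divided power coordinates on $\widehat\OO$. A Hamiltonian algebra is of the {\it first type} if one can take $u=1$. Apart from these, there are finitely many simple Lie algebras of each dimension, by the results of Tyurin, Wilson and Skryabin \cite{Sk}. In all cases $\OO S=W(m;\un)$, and $\dim S\le p^N$ for the Hamiltonian and contact types.

Let $S_{(j)}$ be the standard filtration of $S$, and put $T=S/S_{(0)}$. There is a simple graded algebra $\Ga=\bigoplus_{j\le s}\Ga_j$, of the same type and with the same $m$ and $\un$, such that $\Ga\subseteq\gr S\subseteq\Der\Ga$. It has these properties.
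\begin{itemize}
\item[(C1)] $\s=[\Ga_0,\Ga_0]$ is $\sll_m$ (type $W$ and special type) or $\spp_{2r}$. For special and Hamiltonian algebras $S_{(0)}/S_{(1)}=\s$.
\item[(C2)] $\dim\Ga\ge p^N-2$, and $[\Ga_{-1},\Ga_j]=\Ga_{j-1}$ for $j\le s$. The $\Ga_0$-module $\Ga_s$ is irreducible and nontrivial. Let $|\tau|\ge\nu$ be the degree of $x^{(\tau)}$, where $x_m$ has degree $2$ in the contact case. Then $s\ge|\tau|-3$. In type $W$ we have $s=|\tau|-1$, and in the contact case $s=|\tau|-2$ unless $p\mid r+2$.
\item[(C3)] The negative part $\n$ of $\Der\Ga$ has dimension $N$, and is generated by $\Ga_{-1}$ as a restricted algebra. The degree zero part is $\gl_m$ or $\mathfrak{csp}_{2r}$. Also $\dim(\Der\Ga/\Ga)\le N+2$, and $\Der W(m;\un)=W(m;\un)_p$.
\end{itemize}
For types $W$ and $K$ we have $S_p=\n\oplus\bigoplus_{j\ge0}S_j$. The same holds for the Melikyan algebras, with $\n$ the negative part of $S_p$, and for these $\Der S=S_p$.

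Let $L$ be a restricted algebra with $S_p\subseteq L\subseteq\Der S$, filtered by its action on $S$. Then $\gr L\subseteq\Der\Ga$ has negative part $\n$. So $L_{(0)}$ has codimension $N$, we have $L=S_p+L_{(0)}$, and coinduction from $L_{(0)}$ gives $\Coind k=\OO$.

An irreducible $L_{(0)}$-module $U$ is killed by $L_{(1)}$ and is irreducible over $\s$. The standard filtration of $\Coind U$ has associated graded $\Ga$-module $\OO\otimes U$. The $\n$-invariants of this module are $1\otimes U$, so every nonzero $\Ga$-submodule contains $1\otimes U$.

If $S$ is special or Hamiltonian, let $\OO'$ be the span of the monomials other than $x^{(\tau)}$. Then $\OO'/k$ is an irreducible $\Ga$-module, and every $\Ga$-submodule of $\OO$ of dimension greater than $1$ contains $\OO'$. Indeed, such a submodule contains the linear functions. For Hamiltonian type $\OO'/k\cong\Ga$. For special type $\Ga$ maps the linear functions onto a spanning set of $\sum\partial_j\OO=\OO'$.

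\section{Irreducible modules for the non-classical simple algebras}\label{modules}

In this section $p>3$ and $L=S_p$. Since $S$ generates $L$, submodules and homomorphisms for $S$ and for $L$ are the same. A {\it line} is a module $\Coind\chi$ with $\dim\chi=1$.

\subsection{The graded case and the exceptional weights}

\begin{lemma}\label{graded}
Let $S$ be of type $W$, $K$ or Melikyan, and let $V$ be irreducible. Then $V=V_0\oplus\dots\oplus V_h$ is a graded submodule of $\Coind V_0$. Moreover $V=V_0\oplus S_{(1)}V$, the space of $S_{(1)}$-invariants is $V_h$, and $V_0$ and $V_h$ are irreducible over $S_0$.
\end{lemma}
\begin{proof}
Embed $V$ in $\Coind U$ with $U$ irreducible. Then $V$ contains the $\n$-invariants, which form the degree zero component $U$. So $V=u(S_{(1)})U$. The statements about $V_h$ follow by applying this to $V^*$.
\end{proof}

Now let $S$ be of Cartan type, and let $e\in\s$ be a long root vector (put $e=0$ if $m=1$).

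\begin{lemma}\label{quad}
Let $U$ be an irreducible $L_{(0)}$-module.
\begin{itemize}
\item[(i)] If $e^2U\ne0$, then $\OO\otimes U$ is irreducible over $\Ga$. Hence $M=\Coind U$ is irreducible and $M/S_{(1)}M=U$.
\item[(ii)] If $e^2U=0$, then the highest weight of $U$ for $\s$ is zero or fundamental. So $\dim U\le\binom m\ell$, and $\dim U\le\binom{2r}r$ if $\s=\spp_{2r}$.
\item[(iii)] If $S=W(m;\un)$ and $\Coind U$ is reducible, then $\Coind U\cong\Om^i$ for some $i$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) It suffices to reach the top layer from $1\otimes U$. For $f\in\OO'$ let $D_f\in\Ga$ be $\partial_1f\,\partial_2-\partial_2f\,\partial_1$ in type $W$ and special type. In the other types let it be the Hamiltonian or contact field of $f$, the variables being numbered so that $x_2$ is conjugate to $x_1$. We may take $e=D_{x_1^{(2)}}$. In every case
$$D_f(g\otimes w)=(\partial_1^2f)g\otimes ew+\cdots,$$
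where each omitted term involves $\partial_1$ at most once.

Thus $D_{x_1^{(4)}x_2}$ sends $1\otimes w$ to $x_1^{(2)}x_2\otimes ew$ plus terms of order at least $3$ in $x_1$. Now apply $D_f$ with $f=x^{(\tau-\epsilon_2)}$. Every term but one has order greater than $\tau_1$ in $x_1$, and so vanishes. The remaining term is $-x^{(\tau)}\otimes e^2w$.

(ii) This is the classification of quadratic modules \cite[\S7]{CSUW}. The fundamental modules are subquotients of exterior powers of the natural module.

(iii) By (i) and (ii), $U$ is $\bigwedge^iT^*$ twisted by $a$ times the trace, where $0\le i<m$. Let $t=x_1\partial_1$. Applying first $x_1^{(2)}\partial_1$ and then $x^{(\tau)}\partial_1$ to $1\otimes w$ gives $x^{(\tau)}\otimes(t-t^2)w$. So $t^2=t$ on $U$. This forces $a=0$, or else $i=0$ and $a=1$.
\end{proof}

\subsection{De Rham complexes}\label{derham}
Let $S$ be special or Hamiltonian. Then $S_{(0)}$ acts trivially on one-dimensional $L_{(0)}$-modules. The module coinduced from the trivial $S_{(0)}$-module, using the full enveloping algebras, is $\widehat\OO$. So each line has the form $E=v\OO\subset\widehat\OO$ with $v^{-1}dv\in\Om^1$.

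Then $E\Om$ is a subcomplex of $\widehat\Om$, and $E\Om^i$ is coinduced from a twist of $\bigwedge^iT^*$. Every irreducible $U$ with $e^2U=0$ is a composition factor of such a twist. By transitivity, an $S$-homomorphism into $\widehat\Om^i$ is determined by its values at the origin. For $S=W(m;\un)$ we use the same notation, with $E=\OO$ only.

\begin{lemma}\label{dR}
\begin{itemize}
\item[(i)] Let $S$ be special or of type $W$. Then $B^i(E)=d(E\Om^{i-1})$ is irreducible for $2\le i\le m-1$. Every nontrivial composition factor of $E\Om$ is one of these, or is a composition factor of a line.
\item[(ii)] Let $S$ be special or Hamiltonian. Let $V$ be either a nontrivial composition factor of a line, in which case put $i=1$, or a module $B^i(E)$ as in {\rm(i)}. Then the $\s$-module $V/S_{(1)}V$ has at most one nontrivial composition factor, and that factor is $\bigwedge^iT^*$. In particular $\dim{\rm Hom}_S(V,\widehat\Om^i)\le1$.
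\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $V_1\ne0$ be a submodule of $B^i(E)$, and put $\gamma=dx_3\wedge\dots\wedge dx_i$. Then $\gr V_1$ contains the constant forms. Hence it contains
$$\beta=(x_2^{(2)}\partial_m)(dx_1\wedge dx_m\wedge\gamma)=x_2\,dx_1\wedge dx_2\wedge\gamma.$$
The contraction of $\beta$ with $D=\partial_1x^{(\tau)}\partial_2-\partial_2x^{(\tau)}\partial_1\in\Ga$ is $x^{(\tau)}dx_2\wedge\gamma$.

Lift $\beta$ to $V_1$ and $D$ to $S$. Cartan's formula gives $D\beta=d\iota_D\beta$. So the submodule $d^{-1}(V_1)$ of $E\Om^{i-1}$ meets the top layer, and is therefore all of $E\Om^{i-1}$. This proves irreducibility. The second assertion follows because $S$ acts trivially on cohomology, $B^1(E)$ is a quotient of $E$, and $E\Om^m$ is a line.

(ii) In the first case $\gr V$ is a subquotient of $\OO$. In the second it consists of closed forms in $\Om^i$. So $\gr V$ has at most one nontrivial $\Ga$-composition factor, namely $\OO'/k$ or $d\Om^{i-1}$. This factor is generated under $\Ga_{>0}$ by its lowest layer $\bigwedge^iT^*$. Since $\gr(S_{(1)}V)\supseteq\Ga_{>0}\gr V$, the result follows.
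\end{proof}

\subsection{Hamiltonian algebras}\label{ham}
Let $S$ be Hamiltonian, with form $\omega\in u\Om^2$ and Poisson bivector $\pi$. The module $u^{-1}\OO\cong u^{-1}\OO\,\omega\subset\Om^2$ is a line, and hence so is $u\OO$.

Write $D_f$ for the Hamiltonian field of $f$, and put $P=\{f\in u\OO:D_f\in S\}$. For $D,D'\in S$ the bracket $[D,D']$ is the Hamiltonian field of $\pm\omega(D,D')\in u\OO$. As $S$ is perfect, $S=\{D_f:f\in P\}$. Since $P$ is a submodule of $u\OO$ of dimension greater than $1$, we have $\gr P\supseteq\OO'$.

The codifferential $\delta=\iota_\pi d-d\iota_\pi$ of \cite{Bry} commutes with $S$ and maps $uE\Om$ into $E\Om$. It satisfies
$$\delta^2=0,\qquad d\delta=-\delta d,\qquad\delta(f\beta)=f\delta\beta+\iota_{D_f}\beta,$$
where we fix the sign of $D_f$ by the last formula. Put $\Delta=d\delta$. Cartan's formula gives
\begin{equation}\label{homotopy}
D_f\beta=\Delta(f\beta)\qquad\mbox{whenever }d\beta=\delta\beta=0.
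\end{equation}

In coordinates in which $\omega$ is standard, $\widehat\Om^j=\widehat\OO\otimes\bigwedge^jT^*$ and $\Delta=\sum_{a,b}\partial_a\partial_b\otimes e_{ab}$, where the elements $e_{ab}=e_{ba}$ span $\s$. So for each $\s$-submodule $A\subseteq\bigwedge^jT^*$ the space $\widehat\OO\otimes A$ is stable under $S$ and $\Delta$. It is the largest $S$-submodule whose values at the origin lie in $A$. Its intersection with $E\Om^j$ is therefore the submodule $M(E,A)$ coinduced from the corresponding twist of $A$.

Passing to subquotients, we obtain a homomorphism $\Delta\colon u\Coind U\to\Coind U$ for each irreducible $L_{(0)}$-module $U$ with $e^2U=0$. Here $u\Coind U=u\OO\otimes_\OO\Coind U$. The map is given by the same formula, so it is nonzero exactly when $\s U\ne0$. In that case define
$$V(U)=\Delta(u\Coind U).$$

\begin{lemma}\label{hamlem}
Let $U$ have highest weight $\varpi_i$, where $1\le i\le r$.
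\begin{itemize}
\item[(i)] $V(U)$ is a proper irreducible submodule of $\Coind U$, and $D_f\beta=\Delta(f\beta)$ for all $f\in P$ and $\beta\in V(U)$.
\item[(ii)] Every nontrivial composition factor of a module $E\Om$ is of the form $V(U)$.
\item[(iii)] If $S$ is of the first type, then $V(U)$ has a non-degenerate invariant bilinear form. It is symmetric for odd $i$ and alternating for even $i$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $Z(U)$ be the submodule of those $\beta\in\Coind U$ with $D_f\beta=\Delta(f\beta)$ for all $f\in P$. It contains $V(U)$, by \eqref{homotopy}.

Let $V_1\ne0$ be a submodule of $Z(U)$. Then $\gr V_1$ contains $1\otimes U$, and also $\Ga_1(1\otimes U)\ne0$. As $\gr P\supseteq\OO'$, the module $\gr(PV_1)$ contains $\OO'\otimes U$ and meets the top layer. Hence $PV_1=u\Coind U$, and
$$V_1\supseteq SV_1=\Delta(PV_1)=V(U).$$
So $V(U)$ is irreducible, and $S$ acts trivially on $Z(U)/V(U)$. Finally, $\Delta$ kills $V(U)$ but not $\Coind U$.

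(ii) Put $Z=\ker d\cap\ker\delta$. Since $d$ and $\delta$ anticommute and have square zero, every composition factor of $E\Om$ occurs in $Z\cap E'\Om^j$ for some $j$, with $E'=E$ or $u^{-1}E$.

Filter this module by its intersections with the $M(E',A)$, where $A$ runs through a composition series of $\bigwedge^jT^*$. By \eqref{homotopy}, each quotient embeds in some $Z(U)$, defined as above. If $\s U=0$, then $S$ kills $Z(U)$. Otherwise $V(U)$ is the only nontrivial composition factor of $Z(U)$.

(iii) Now $L$ kills $\omega\in\Om^2$. So $L_{(0)}/L_{(1)}=\s$, and the only line is $\OO$. The bivector $\pi$ defines an $\OO$-valued pairing on $\Om^i$ with symmetry $(-1)^i$. Integrating it against the volume form of $\omega$ gives an invariant $k$-valued pairing $\langle\ ,\ \rangle$. For these pairings $d$ and $\delta$ are adjoint up to sign, since $\delta=\pm{*}d{*}$ \cite{Bry} and exact forms have integral zero. So $\Delta^*=\pm\Delta$.

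Let $A$ be the ${\rm Sp}_{2r}$-submodule of $\bigwedge^iT^*$ generated by a highest weight vector. Then $U=A/(A\cap A^\perp)$, so the pairing descends to a non-degenerate one on $\Coind U$. On $\OO\otimes U$ the operators $\partial_a\partial_b$ are self-adjoint and the $e_{ab}$ are skew-adjoint. Hence $\Delta^*=-\Delta$. The required form is $(\Delta\alpha,\Delta\beta)\mapsto\langle\Delta\alpha,\beta\rangle$.
\end{proof}

\subsection{Irreducible coinduced modules}

\begin{lemma}\label{canon}
Let $S$ be of Cartan or Melikyan type, and let $V=\Coind U$ be irreducible. If $S$ is special or Hamiltonian and $\dim U=1$, then $\M V=S_{(0)}V$. In all other cases $\M V=S_{(1)}V$. In particular, $\M V$ does not depend on the way in which $V$ is presented as a coinduced module.
\end{lemma}
\begin{proof}
For the graded types this follows from Lemma~\ref{graded}, and for $e^2U\ne0$ from Lemma~\ref{quad}(i). So let $S$ be special or Hamiltonian, and let $e^2U=0$.

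If $\s U\ne0$, then $\Coind U$ is reducible. In the special case this is because it is $E\Om^i$ with $0<i<m$; in the Hamiltonian case it is Lemma~\ref{hamlem}(i). So $V$ is a line.

Each $S_{(0)}$-invariant functional on $V$ lifts to a homomorphism $\iota\colon V\to\widehat\OO$. The map $\iota\mapsto d\iota$ is injective, because $V$ has no trivial quotient. By Lemma~\ref{dR}(ii), $S_{(0)}V$ has codimension $1$, and so it equals $\M V$.
\end{proof}

\section{The reduction theorem}

In this section $p>3$. If $\g\ne\sll(V)$, let $\sigma$ be the adjoint involution of $\End V$. Note that $\g$ contains no nonzero scalars. Since $\g$ is simple, a maximal subalgebra $\m$ is self-normalising, and hence restricted.

\subsection{Subalgebras normalising a truncated polynomial ring}

\begin{lemma}\label{imp}
Let $\m$ be maximal in $\g$ and irreducible on $V$. Suppose that $\m$ normalises a unital subalgebra $C\cong\OO(c;\uo)$ of $\End V$ with $c\ge1$, and that $\sigma(C)=C$ if $\sigma$ is defined. Then $\g\ne\sll(V)$ and $\m=\n_\g(C)=\e(V_0,c)$ for some $V_0$.
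\end{lemma}
\begin{proof}
If $J$ is a nonzero proper $\m$-stable ideal of $C$, then $JV$ is a nonzero proper submodule. So $\m$ is transitive on $C$, and $V$ is free over $C$ by (I1). In particular $p\mid\dim V$, so $\g\ne\sll(V)$.

The automorphism $\sigma$ of $C$ commutes with $\ad\m$. So $(\sigma-1)C$ is an $\m$-stable subspace of the maximal ideal, and is therefore zero. It follows that $(v,w)=\int b(v,w)$ for a non-degenerate $C$-bilinear form $b$, which is symmetric or alternating. As $C$ is local and $p\ne2$, this form is extended from a form over $k$.

So $V=V_0\otimes C$ as in the introduction. If $x\in\g$ induces the derivation $D$ of $C$, then $x-D-\frac12{\rm div}\,D$ is $C$-linear and skew-adjoint. Hence $\n_\g(C)=\e(V_0,c)$. This is a proper subalgebra of $\g$ containing $\m$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
We prove a more precise statement.

\begin{prop}\label{red}
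A maximal subalgebra $\m$ of $\g(V)$ is one of the following:
\begin{itemize}
\item[(a)] the stabiliser of a subspace, which is totally singular or non-degenerate if $V$ has a form;
\item[(b)] an irreducible exotic semidirect product;
\item[(c)] $\g(W)\otimes1+1\otimes\g(W')$, where $V=W\otimes W'$ and $\dim W\ge\dim W'\ge2$;
\item[(d)] $\n_\g(S)\subseteq\Der S$, where $S$ is classical simple and irreducible on $V$;
\item[(e)] $\n_\g(S)\subseteq\Der S$, where $S$ and $V$ are as in Theorem~\ref{T1}{\rm(iii)}.
\end{itemize}
The subalgebras in {\rm(a)}, {\rm(c)} and {\rm(d)} are algebraic. Those in {\rm(a)--(d)} form finitely many conjugacy classes.
\end{prop}
\begin{proof}
If $\m$ is reducible, a minimal submodule gives (a). So suppose that $\m$ is irreducible.

Let $I\ne0$ be an ideal of $\m$, and let $A$ be the unital subalgebra of $\End V$ that it generates. If $V_1$ is an irreducible $I$-submodule of $V$, the filtration $u_j(\m)V_1$ shows that all composition factors of $V$ over $I$ are isomorphic. Hence $A/{\rm rad}\,A$ is simple. A nonzero $\m$-stable ideal $J$ of $A$ satisfies $JV=V$. So it is not nilpotent, and $J=A$. By Block's theorem on differentiably simple algebras \cite{Bl},
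$$A\cong{\rm Mat}_w(k)\otimes\OO(c;\uo).$$
Note that $A$ is $\sigma$-stable whenever $\sigma$ is defined.

If $c\ge1$, apply Lemma~\ref{imp} to the centre of $A$ to get (b). If $c=0$, then $w>1$, as $I$ does not consist of scalars. If also $w<\dim V$, then $A$ and its commutant give a tensor decomposition of $V$. The form, if there is one, is a product of forms on the factors, and the normaliser of $A$ in $\g$ is as in (c).

So we may assume that every nonzero ideal of $\m$ is irreducible on $V$. Then $\m$ is semisimple, with a unique minimal ideal $S$ on which it acts faithfully. By \cite{Bl}, $S\cong S_1\otimes\OO(t;\uo)$ with $S_1$ simple. If $x\in S_1\otimes\M$, a high $p$-power of $x$ centralises $S$, and so vanishes. Engel's theorem now shows that this ideal of $S$ is zero. So $S$ is simple and $\m=\n_\g(S)$.

Suppose that $S$ is classical. By Curtis's theorem, $V$ comes from a module with restricted highest weight for the simply connected group of the same type. The image $M$ of this group normalises $S$. It therefore preserves the invariant form, if there is one, so $M\subset G$ and $\Lie(M)\subseteq\m$. As $\dim M=\dim\Der S$ by \cite[Lemma~2.7]{BGP}, we have $\m=\Lie(M)$.

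Suppose that $S$ is not classical. Its $p$-envelope in $\m$ is $L=S_p$. Assume that $V$ is coinduced. We show that (b) holds. Let $C\subset\End V$ be the image of $\OO$. By Lemma~\ref{canon}, $\M V$ is stable under $\m_{(0)}$. Since $\m=L+\m_{(0)}$, the module $V$ is also coinduced from the $\m_{(0)}$-module $V/\M V$, and so $\m$ normalises $C$.

If $V$ has a form, the isomorphism $V\cong V^*$ gives a second presentation of $V$ as a coinduced module, in which $\OO$ acts through $\sigma(C)$. By Lemma~\ref{canon} and (I1), the two $\OO$-module structures coincide. So Lemma~\ref{imp} applies.

In cases (a), (c) and (d) we have $\m=\Lie(M)$ for a connected subgroup $M$, which must be maximal because $\m$ is. Finiteness holds because there are finitely many classical simple algebras of bounded dimension, each has finitely many irreducible restricted modules, and an invariant form on an irreducible module is unique up to a scalar.
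\end{proof}

\section{Estimates for the algebras of Cartan type}

In this section $p>5$ and $S$ is of Cartan type. Except in Lemma~\ref{deep}, $L=S_p$.

\subsection{Vectors of high order}

\begin{lemma}\label{deep}
Let $S_p\subseteq L\subseteq\Der S$ be restricted. Let $V\subseteq\Coind U$ be an irreducible $L$-module with $SV\ne0$, where $U$ is irreducible. Then $Y=V\cap\M^{\nu-3}\Coind U$ is nonzero, and the following hold:
\begin{itemize}
\item[(i)] $u_j(L)Y\ne V$ for $j<\nu-3$;
\item[(ii)] $\dim V\ge(p-3)p^{N-1}$;
\item[(iii)] if a restricted subalgebra $L^\circ\subseteq L$ is irreducible on $V$, then $L^\circ+L_{(0)}=L$.
\end{itemize}
\end{lemma}
\begin{proof}
In each type, $S$ contains an element $D\ne0$ whose coefficients are combinations of the $x^{(\tau-\beta)}$ with $\sum\beta_i\le2$. One may lift $x^{(\tau)}\partial_1$, or $\partial_1x^{(\tau)}\partial_2-\partial_2x^{(\tau)}\partial_1$, or the Hamiltonian or contact field of $x^{(\tau-\epsilon_1)}$. Thus $D\in\M^{\nu-2}\Der\OO$.

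Bracketing $D$ with at most $\nu-4$ elements of $L$ gives an element of $L\cap\M^2\Der\OO$. Such an element acts trivially on $L/L_{(0)}$, so it lies in $L_{(1)}$ and kills $U$. By (I2), $0\ne DV\subseteq Y$.

(i) Elements of $L$ lower the $\M$-adic order by at most one, while $\ev(V)=U$.

(ii) Regard $\OO$ as a truncated polynomial ring in $N$ variables. The $\M$-adic graded space of $V$ is stable under all $N$ partial derivatives, and it contains a nonzero element of degree at least $\nu-3$. The leading monomial of that element, in any monomial order, has at least $(p-3)p^{N-1}$ divisors. They are the leading monomials of linearly independent derivatives.

(iii) Suppose that $H=L^\circ\cap L_{(0)}$ has codimension $c<N$ in $L^\circ$. The restriction map $\Coind U\to\Coind_H^{L^\circ}U$ is nonzero on $V$, and hence injective on $V$. But it kills $Y$, since $\nu-3>c(p-1)$.
\end{proof}

\begin{lemma}\label{lines}
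A nontrivial composition factor of a line is either the line itself or of function type. The only nontrivial composition factor of $\OO$ is $S\OO/(k\cap S\OO)$. Either $S\OO=\OO$, or $S\OO$ is the kernel of an invariant functional, which is unique up to a scalar.
\end{lemma}
\begin{proof}
Since $2(p-3)>p$, Lemma~\ref{deep}(ii) shows that a line has just one nontrivial composition factor. So if it is reducible, it or its dual has a nonzero invariant vector. By transitivity such a vector does not vanish at the origin. It is therefore unique up to a scalar, and it identifies the line with $\OO$. Finally, $S\OO/(k\cap S\OO)$ has no trivial submodule or quotient, since $S$ is perfect.
\end{proof}

\subsection{Subalgebras of small codimension}

\begin{lemma}\label{codim}
Let $H$ be a proper restricted subalgebra of $L$.
\begin{itemize}
\item[(i)] If $H+L_{(0)}=L$, then $S\cap H$ has codimension at least $3N/2$ in $S$.
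\item[(ii)] If $H$ has codimension less than $N+\max(\ell,1)$, then $H\subseteq L_{(0)}$ and the image of $H$ in $L_{(0)}/L_{(1)}$ contains $\s$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Put $B=S\cap H$. Then $B\ne S$, since $S$ generates $L$. Suppose that its codimension $a$ is less than $3N/2$. Then $a\le s/2$, because $s\ge6N-3$.

The graded subalgebra $\bar B=\Ga\cap\gr B$ has codimension at most $a$ in $\Ga$. It is stable under $\Ga_{-1}\subseteq\gr H$. It contains $\Ga_j$ for some $j\ge s-a$, and hence by (C2) for all $j\le\lceil s/2\rceil$.

If $i+j=s$, $j\ge1$ and $[\Ga_i,\Ga_j]=0$, then (C2) and the Jacobi identity give $[\Ga_{i+1},\Ga_{j-1}]=0$. Iterating leads to $[\Ga_s,\Ga_0]=0$, which is false. So $\bar B\cap\Ga_s\ne0$, and (C2) gives $\bar B=\Ga$.

Now put $B_0=B$ and $B_{j+1}=\{b\in B_j:[b,S]\subseteq B_j\}$. These ideals of $B$ decrease to zero, since $S$ is simple. Also $B_1\ne0$, since $\dim B\ge p^N-2>a^2$. The last nonzero $B_j$ is thus an abelian ideal of $B$. This is impossible, because $\Ga\subseteq\gr B\subseteq\Der\Ga$.

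(ii) Let $\aaa=\n\cap\gr H$, and let $t=\dim\aaa$. If $\aaa\supseteq\Ga_{-1}$, then $\aaa=\n$ by (C3), which contradicts (i). So the annihilator $\Xi\subseteq\Ga_{-1}^*$ of $\aaa\cap\Ga_{-1}$ has dimension $q\ge1$, and $q+t\ge2\ell$. Extend the elements of $\Xi$ by zero to $\Ga$.

We claim that for $0\ne\xi\in\Xi$ the map $w\mapsto\xi\circ\ad w$ is injective on $u_2(\n)$. The pairing $(w,f)\mapsto(wf)(0)$ between $u(\n)$ and $\OO$ is perfect. In type $W$ the claim follows by evaluating on $\OO\partial_i$, where $\xi(\partial_i)\ne0$.

In the other types there is an $\n$-equivariant map $f\mapsto D_f$ from the span of the non-top monomials to $\Ga$, such that $\xi(D_f)=(yf)(0)$ for some $0\ne y\in\Ga_{-1}$. It is given by Hamiltonian or contact fields, or in special type by $\partial_if\,\partial_j-\partial_jf\,\partial_i$ for suitable $i,j$. For $0\ne w\in u_2(\n)$, the element $yw$ is nonzero and has PBW degree at most $3<\nu$. So it does not annihilate all the non-top monomials, and the claim follows.

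Suppose that $t\ge1$. The functionals $\xi\circ\ad y$ and $\xi\circ(\ad y)^2$, with $\xi\in\Xi$ and $y\in\aaa$, vanish on $\Ga\cap\gr H$ and on $\Ga_{<0}$. Fixing $\xi$, we see that they span a space of dimension at least $2t$. Fixing a homogeneous $y$, we see that the dimension is at least $2q$. So the codimension of $H$ is at least
$$N-t+2\max(q,t)\ \ge\ N+\max(\ell,1),$$
a contradiction. Hence $H\subseteq L_{(0)}$.

It remains to check that a proper subalgebra of $\s$ has codimension at least $\ell$. By Borel's fixed point theorem we may assume that it is stable under a Borel subgroup. Then it misses the lowest root vector. It also misses one vector from each pair of root vectors whose roots add up to the lowest root. This gives codimension at least $m-1$ in $\sll_m$, and at least $r$ in $\spp_{2r}$.
\end{proof}

\begin{lemma}\label{small}
Let $V$ be an irreducible module which is not coinduced. Let $H$ be a proper restricted subalgebra of $L$ whose codimension $c$ satisfies $(p-3)p^{c-1}\le\dim V$. Then the conclusion of Lemma~\ref{codim}{\rm(ii)} holds.
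\end{lemma}
\begin{proof}
Embed $V$ in $\Coind U$ with $U$ irreducible. Then $e^2U=0$ by Lemma~\ref{quad}(i), and $p^{c-N}\le\frac74\dim U$. If $\ell=0$, this gives $c\le N$. Otherwise $\dim U\le\binom{2\ell+1}{\ell}<4^\ell$, so $p^{c-N}<7^\ell$.
\end{proof}

\subsection{Generating a module in few steps}
We first check that the modules in (1)--(6) of Theorem~\ref{T2} are irreducible and not coinduced, and that those in (4)--(6) are not of function type. Irreducibility was proved in Lemmas~\ref{dR}, \ref{hamlem} and \ref{lines}. For (1)--(4) the rest follows from the dimensions, and for (6) it is part of the definition. In (5) the module $V/S_{(1)}V$ has $U$ as a quotient. So $V$ is not a composition factor of a line, by Lemma~\ref{dR}(ii), and it is not coinduced, by Lemma~\ref{quad}(i) and the proof of Lemma~\ref{canon}.

\begin{lemma}\label{steps}
\begin{itemize}
\item[(i)] Let $S$ be of type $W$ or $K$, and let $V=V_0\oplus\dots\oplus V_h$ be nontrivial and irreducible. Then $h\ge s$, and $u_{1+h-s}(L)v\cap V_h\ne0$ for every $0\ne v\in V$.
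\item[(ii)] Let $(S,V)$ be as in {\rm(4)}, {\rm(5)} or {\rm(6)}. Let $H\subseteq L_{(0)}$ be a subalgebra whose image in $L_{(0)}/L_{(1)}$ contains $\s$. Then $V=u_{\nu+2}(L)Y$ for every nonzero $H$-stable subspace $Y$ of $V$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For $0\le j\le s$, let $K_j$ be the set of $v\in V_j$ killed by every $S_i$ with $i\ge s-j$. Since $S_s$ commutes with $S_{(1)}$ and acts nontrivially on $V$, it does not kill $V_0$. So $h\ge s$, and $K_0=0$ by the irreducibility of $V_0$.

We have $S_{-1}K_j\subseteq K_{j-1}$, and the $S_{-1}$-invariants of $V$ lie in $V_0$. Hence all the $K_j$ are zero. So one element of $S$ moves any $v\ne0$ to a nonzero vector whose lowest component has degree at least $s$. By Lemma~\ref{graded}, at most $h-s$ further elements move it to a nonzero vector of $V_h$.

(ii) In cases (4) and (6) we have $h<|\tau|$, since $V$ is not coinduced. So $1+h-s\le3$. By (i), $u_3(L)Y\cap V_h$ is a nonzero $H$-submodule of $V_h$, and so it equals $V_h$. Now $V=u(\n)V_h$. In a homogeneous basis of $\n$, the only PBW monomial of length $\nu$ has degree $-|\tau|$, and so it kills $V$. Thus $V=u_{\nu-1}(L)V_h$, as required.

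In case (5), let $Y_0$ be the image under $\Delta$ of the top layer of $u\Coind U$. It is an irreducible $L_{(0)}$-submodule of $V$, and $V=u_\nu(L)Y_0$.

Take $0\ne\beta\in Y$. If $\ev\beta\ne0$, apply a suitable element of $S_{(1)}$ to obtain a nonzero vector vanishing at the origin. So after at most one step, the leading term of $\beta$ has positive degree. Choose a monomial occurring in it, and let $f\in P$ have the complementary monomial as its leading term. Then $f\beta$ is a nonzero element of the top layer. Hence $0\ne D_f\beta=\Delta(f\beta)\in Y_0$. As before, it follows that $Y_0\subseteq u_2(L)Y$.
\end{proof}

\subsection{Elements of small rank}

\begin{lemma}\label{rank}
If $(S,V)$ is as in {\rm(1)--(6)}, then $S$ has a nonzero nilpotent element whose rank $\rho$ on $V$ satisfies $2\rho(\rho+1)<\dim V$.
\end{lemma}
\begin{proof}
In cases (1), (2) and (4) we have $V=d\Om^{i-1}$ with $1\le i\le m$. The element $x^{(\tau)}\partial_1$ acts by $\beta\mapsto d(x^{(\tau)}\iota_{\partial_1}\beta)$. So $\rho\le\binom{m-1}{i-1}\le2^{m-1}$. Now use \eqref{dimB} and the inequality $2^m+2<7^m-1$.

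In case (3) with $N\ge3$, a lift of $\partial_1x^{(\tau)}\partial_2-\partial_2x^{(\tau)}\partial_1$ maps $\OO$ into the span of $x^{(\tau-\epsilon_1)}$, $x^{(\tau-\epsilon_2)}$ and $x^{(\tau)}$. So $\rho\le3$.

In case (5), and in case (3) with $N=2$, we have $V=V(U)$. Take $f\in P$ with leading term $x^{(\tau-\epsilon_1)}$. Then $\dim f\OO=2$, so $D_f$ has rank $\rho\le2\dim U$ by Lemma~\ref{hamlem}(i). If $r=1$, then $\rho\le4$ and $\dim V\ge47$. If $r\ge2$, then $\rho\le4^r$, while $\dim V\ge4\cdot7^{2r-1}$ by Lemma~\ref{deep}(ii). This suffices.

In case (6) we have $\dim V\ge4\cdot7^{2r}$. An element of $S_s$ kills $V_j$ for $j>h-s$. If $p\nmid r+2$, then $h-s\le1$, and so $\rho\le(2r+1)\binom{2r}r$. If $p\mid r+2$, then $r\ge5$ and $h-s\le2$, and so $\rho\le(2r^2+3r+2)\binom{2r}r$. The required inequality holds for the first bound at $r=1$, where $84<196$. It holds for the second at $r=5$, where $\rho\le16884$. In these ranges each bound grows by a factor less than $7$ when $r$ increases by one.
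\end{proof}

\begin{lemma}\label{classical}
\begin{itemize}
\item[(i)] If $a\in\End W$ is nilpotent and $0\ne b\in\End W'$, then $a\otimes1+1\otimes b$ has rank at least $\dim W$.
\item[(ii)] Let $S'\subset\gl(V)$ be an irreducible restricted classical simple algebra other than $\sll(V)$, $\so(V)$ or $\spp(V)$. If $S'$ has a nonzero element of rank $\rho$, then $\dim V\le2\rho(\rho+1)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The element $a$ is conjugate to each of its nonzero multiples, and rank is lower semicontinuous.

(ii) By Borel's fixed point theorem, long root elements have rank at most $\rho$. By \cite{CSUW}, $S'$ is generated by $\gamma$ long root elements, where $\gamma=n+1,\,n+1,\,2n,\,n$ in types ${\rm A}_n$, ${\rm B}_n$, ${\rm C}_n$, ${\rm D}_n$, and $\gamma\le5$ in the exceptional types. The images of these generators span a submodule, so $\dim V\le\gamma\rho$.

The lists of small modules in \cite{Lu} show that $\dim V\ge\frac12\gamma(\gamma-1)-2$ when $V$ is not a natural module. Hence $\gamma\le2\rho+2$.
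\end{proof}

\section{The non-algebraic maximal subalgebras}

We now prove Theorem~\ref{T2}, so $p>5$. Each algebra in that theorem has a non-classical simple composition factor, and so is not algebraic.

\subsection{The list is complete}\label{nec}
If $V_0$ is orthogonal of dimension $2$, then $\e(V_0,c)$ is reducible and properly contained in the stabiliser of a totally singular subspace.

If $p=7$, then $\Lie({\rm G}_2)\subset\so_7$ has a maximal Witt subalgebra \cite{HS}. It is irreducible on the $7$-dimensional module. Indeed, it would otherwise stabilise a one-dimensional subspace, and the stabiliser in $\Lie({\rm G}_2)$ of such a subspace has dimension at least $8$. An irreducible self-dual $W(1;\uo)$-module of dimension $p$ is the one that defines $\e(k,1)$, by Lemmas~\ref{quad}(iii) and \ref{canon}. So $\e(k,1)$ is not maximal in $\so_7$.

Now let $\m=\n_\g(S)$ be as in Proposition~\ref{red}(e). We shall use the following remark:
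\begin{quote}
$(*)$ If $\m$ normalises a simple algebra $\widehat S$ with $S\subseteq\widehat S\subsetneq\g$, then $\widehat S=S$.
\end{quote}
Indeed, $\m=\n_\g(\widehat S)$ by maximality, so $S$ is an ideal of $\widehat S$. Taking $\widehat S=\so(V)$ or $\spp(V)$ shows that $V$ is not self-dual when $\g=\sll(V)$.

{\it Modules of function type.} Dualising if necessary, we may assume that $V=S\OO/(k\cap S\OO)$. The algebra $\m$ acts on $\OO$ by derivations. By Schur's lemma, the induced action on $V$ differs from the given one by scalars.

Suppose that $S\OO$ is the kernel of a functional. By transitivity this kernel contains no nonzero ideal. So the functional is integration against a volume form on $\OO\cong\OO(N;\uo)$. The simple algebra $\widehat S$ attached to that volume form contains $S$, is normalised by $\m$, and preserves the form $\int fg$ on $V$. So $(*)$ gives case (3).

Suppose that $S\OO=\OO$, so that $V=\OO/k$. If $m=1$, then $V$ has the invariant alternating form $\int f\,dg$, and we are in case (2). If $m>1$, we claim that $V$ is not self-dual. Then $(*)$, with $\widehat S=W(N;\uo)$, gives case (1).

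To prove the claim, note that $V^*$ is a submodule of a line. So if $V\cong V^*$, then $V$ has a one-dimensional $L_{(0)}$-quotient. In types $W$ and $K$ this contradicts Lemma~\ref{graded}, since the lowest layer of $\OO/k$ has dimension greater than $1$. In the other types it gives an embedding $\iota\colon V\to\widehat\OO$. By Lemma~\ref{dR}(ii) we may scale $\iota$ so that $d\iota(f+k)=df$. Then $f\mapsto f-\iota(f+k)$ is a nonzero invariant functional on $\OO$, a contradiction.

{\it Other modules.} By Lemma~\ref{lines}, $V$ is now not a composition factor of a line. In type $W$, Lemmas~\ref{quad} and \ref{dR} give case (4). In contact type we have case (6). In Hamiltonian type $V=V(U)$ by Lemma~\ref{hamlem}(ii). If $U$ has highest weight $\varpi_1$, then $V(U)\subseteq dE$ for a line $E$. So we are in case (5).

It remains to exclude special $S$. Here $V=B^i(E)$ with $2\le i\le m-1$, and the larger algebra $\widehat S=W(m;\un)$ acts on $V$. Any $x\in\m$ acts on $\OO$ and normalises $\OO S=\widehat S$. By (C3), the resulting derivation of $\widehat S$ is induced by an element $w$ of the $p$-envelope of $\widehat S$ in $\gl(V)$. Then $x-w$ centralises $S$, and so is a scalar. Thus $\m$ normalises $\widehat S\subset\sll(V)$.

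Integration identifies $V^*$ with $B^{m+1-i}(E^{-1})$ as an $\widehat S$-module. By Lemma~\ref{dR}(ii), an $S$-isomorphism $V\to V^*$ can exist only if $m+1-i=i$, and it is then a multiple of the identity map inside $\widehat\Om^i$. So it commutes with $\widehat S$. Hence $\widehat S\subset\g$ in all cases, contrary to $(*)$.

\subsection{Maximality of the normalisers}
Let $(S,V)$ and $\g$ be as in Theorem~\ref{T2}(ii), and put $L=S_p$. Let $\m'$ be a maximal subalgebra containing $\n_\g(S)$. We go through the cases of Proposition~\ref{red}. Case (a) is impossible, as $S$ is irreducible.

In case (b), $L$ acts transitively on $\OO(c;\uo)$. So $V$ is coinduced from a subalgebra $H$ of codimension $c$, and $p^c\le\dim V$. By Lemma~\ref{small}, $H\subseteq L_{(0)}$. Then $V$ is coinduced from $L_{(0)}$, which is false.

In case (c), $S$ projects injectively to both summands. By Lemma~\ref{classical}(i), any nonzero nilpotent element of $S$ has rank $\rho$ with $\dim V\le\rho^2$. In case (d), $S$ lies in the classical socle of $\m'$. That socle is not $\so(V)$ or $\spp(V)$, by our choice of $\g$, so Lemma~\ref{classical}(ii) applies. Both cases contradict Lemma~\ref{rank}.

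So $\m'=\n_\g(S')$ with $S'$ of Cartan type. By \S\ref{nec}, the pair $(S',V)$ is also in the list (1)--(6). We use primes for the data attached to $S'$. It suffices to prove that $S'=S$.

{\it Step 1: the two algebras act on the same ring.} Put $H=L\cap\m'_{(0)}$. By Lemma~\ref{deep}(iii), applied to $\m'$, the codimension of $H$ in $L$ is $N'$. By Lemmas~\ref{deep}(ii) and \ref{small}, $H\subseteq L_{(0)}$ and the image of $H$ contains $\s$. In particular $N'\ge N$.

In cases (1)--(3) we have $(p-3)p^{N'-1}\le\dim V<p^N$, so $N'=N$. In cases (4)--(6), let $Y$ be the subspace given by Lemma~\ref{deep} for $\m'$. It is nonzero and $H$-stable. By Lemma~\ref{steps}(ii),
$$V=u_{\nu+2}(L)Y\subseteq u_{\nu+2}(\m')Y.$$
So Lemma~\ref{deep}(i) gives $\nu+2\ge\nu'-3$, that is, $(N'-N)(p-1)\le5$. Again $N'=N$.

Therefore $H=L_{(0)}$, and the rings $\OO$ attached to $S$ and $S'$ coincide. Moreover $\dim\m'/S'\le N+2<\dim S$. So the ideal $S\cap S'$ of $S$ is nonzero, and $S\subseteq S'$.

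{\it Step 2: $S'$ as in {\rm(1)--(3)}.} Then $V$ is of function type for $S$ as well. The type of $\g$ shows that $S$ and $S'$ belong to the same case. In cases (1) and (2) they have equal dimensions. In case (3) they are attached to the same volume form, by the uniqueness in Lemma~\ref{lines}. So $S=S'$.

{\it Step 3: $S'$ as in {\rm(5)} or {\rm(6)}.} Then $N\ge3$ and $\dim S'\le p^N\le\dim S+2$. Apply Lemma~\ref{codim}(i) to the transitive subalgebra $L$ of $S'_p$. It shows that $L=S'_p$, and taking derived algebras gives $S=S'$.

{\it Step 4: $S'$ as in {\rm(4)}.} Here $S'=W(m';\un')$. Replacing $V$ by its dual if necessary, we have $V=d\Om^j$ with $1\le j<m'/2$. As $\dim V>p^N$, the algebra $S$ is of type $W$, Hamiltonian or contact. We have $T\subseteq T'\subseteq L/L_{(0)}$. Since $[L,L]\subseteq S$, the action of $L_{(0)}$ on $T'/T$ is trivial.

Let $A$ be a nonzero $L_{(0)}$-submodule of $\bigwedge^jT'^*$. Then $\Coind A$ is an $L$-submodule of $\Om^j$. The map $d$ is nonzero on it, being injective on the top layer. So $d$ maps it onto $V$. By \eqref{dimB}, and since $\binom{m'-1}j<p^N$, we get
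\begin{equation}\label{big}
\dim A\ \ge\ \binom{m'-1}j\ >\ \frac12\binom{m'}j.
\end{equation}
If $m'>m$, or if $S$ is contact, then $L_{(0)}$ stabilises a one-dimensional subspace $k\xi$ of $T'^*$. Now $A=\xi\wedge\bigwedge^{j-1}T'^*$ has dimension $\binom{m'-1}{j-1}<\binom{m'-1}j$, contrary to \eqref{big}. So $m'=m$, and $S$ is not contact.

Suppose that $S$ is Hamiltonian. Then $\bigwedge^jT^*$ is self-dual up to a character, so \eqref{big} forces it to be irreducible. For $j\ge2$ it has the nonzero proper submodule $\omega(0)\wedge\bigwedge^{j-2}T^*$. Hence $j=1$. But then $V$ maps onto $\bigwedge^2T^*$, which has a one-dimensional quotient. By (I3), $\dim V\le p^N$, a contradiction.

So $S$ is of type $W$. Then $\dim S=mp^N=\dim S'$, and $S=S'$.

\subsection{Maximality of the exotic semidirect products}
Let $\e=\e(V_0,c)$ be as in Theorem~\ref{T2}(i), and let $C=\OO(c;\uo)$. Put $J=\g(V_0)\otimes C$ if $\dim V_0>1$, and $J=\e$ if $\dim V_0=1$. We record three properties.

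First, the commutant of $J$ in $\End V$ is $C$ or $k$, respectively, and $\e$ is irreducible. For $\dim V_0=1$ this follows from Lemma~\ref{quad}(iii).

Second, $J$ is generated as an ideal of $\e$ by nilpotent elements of rank at most $2$. These are the $X\otimes x^{(\tau)}$ with $X$ a long root vector of a simple ideal of $\g(V_0)$, or $x^{(\tau)}\partial_1$ if $\dim V_0=1$.

Third, we have
\begin{equation}\label{esteps}
V=u_{c(p-1)+2}(\e)v\qquad\mbox{for every }0\ne v\in V.
\end{equation}
For $\dim V_0=1$ this follows from Lemma~\ref{steps}(i). Otherwise, choose $f\in C$ with $fv=v_0\otimes x^{(\tau)}\ne0$. Then $Jv\supseteq\g(V_0)v_0\otimes x^{(\tau)}$. One more step gives all of $V_0\otimes x^{(\tau)}$, and $c(p-1)$ derivatives then give $V$.

Let $\m'\supseteq\e$ be maximal. Case (a) of Proposition~\ref{red} is impossible. In case (c) we have $\dim W>2$. By Lemma~\ref{classical}(i), $J\subseteq\g(W)\otimes1$, so the commutant of $J$ is not commutative. This is false.

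In case (d), Lemma~\ref{classical}(ii) gives $\dim V\le12$. So $\dim V=p\in\{7,11\}$ and $\e=W(1;\uo)$. By \cite{Lu}, the only classical simple algebra of dimension at least $p$ with a non-natural irreducible module of dimension $p\in\{7,11\}$ is $\Lie({\rm G}_2)$, for $p=7$. That case has been excluded.

In cases (b) and (e), $\m'$ acts transitively on a ring $C'\cong\OO(N';\uo)$, and in case (e) it acts faithfully. There is a vector $v\ne0$ with $u_j(\m')v\ne V$ for $j<N'(p-1)-3$. In case (b) take $v$ in the top layer, and in case (e) use Lemma~\ref{deep}(i). So \eqref{esteps} gives $N'\le c$. Let $\psi\colon\e\to W(N';\uo)$ be the resulting restricted homomorphism.

If $\dim V_0=1$, then $\psi\ne0$, by Schur's lemma in case (b). Comparing dimensions shows that $N'=c$ and that $\psi$ is an isomorphism. It follows that $\m'=\e$.

Let $\dim V_0>1$, and let $J_1\subseteq J$ be a minimal ideal of $\e$. The algebra $J_1\rtimes W(c;\uo)$ acts faithfully on $J_1$ and contains a torus of dimension $c+1$. Tori of $W(N';\uo)$ have dimension at most $N'$, so $\ker\psi$ does not centralise $J_1$. Hence $J_1\subseteq\ker\psi$.

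Thus $\psi(J)=0$. So we are in case (b), and $C'$ lies in the commutant $C$ of $J$. A $W(c;\uo)$-stable subalgebra of $C$ that properly contains $k$ is equal to $C$. So $C'=C$ and $\m'=\e$. This completes the proof of Theorem~\ref{T2}.

\section{The number of conjugacy classes}

\subsection{Finiteness in type ${\rm A}$}\label{finA}
Let $p>3$. By Proposition~\ref{red}, only case (e) can contribute infinitely many classes. A given $S$ has finitely many irreducible $S_p$-modules, and so contributes finitely many. By \S\ref{cartan}, it remains to consider Hamiltonian algebras of the first type.

For these $V=V(U)$, by Lemmas~\ref{quad} and \ref{hamlem}(ii). So $V$ is self-dual, by Lemma~\ref{hamlem}(iii). Then $\n_{\sll(V)}(S)$ lies in $\so(V)$ or $\spp(V)$, and is not maximal in $\sll(V)$. This proves Theorem~\ref{T3}(i).

\subsection{A dimension formula}
From now on $p>5$. Let $r\in\{2,3\}$, and let $\omega$ be a symplectic form with coefficients in $\OO(2r;\uo)$. Let $U$ be the primitive part of $\bigwedge^rT^*$. It is irreducible of highest weight $\varpi_r$. Put $V_\omega=V(U)$, and let $\kappa$ be the dimension of the kernel of $[\omega]\wedge\colon H^{r-1}(\Om)\to H^{r+1}(\Om)$.

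\begin{lemma}\label{dimV}
We have $\dim V_\omega=2(p^4-1)-\kappa$ if $r=2$, and $\dim V_\omega=5(p^6-1)-\kappa$ if $r=3$.
\end{lemma}
\begin{proof}
Since $p>r$, the map $\omega\wedge\colon\Om^{r-1}\to\Om^{r+1}$ is bijective. Also $\Om^r$ is the direct sum of $\omega\wedge\Om^{r-2}$ and the primitive forms. For $\alpha\in\Om^r$ write $d\alpha=\omega\wedge\beta$, and put $R\alpha=d\beta$. Then $R$ kills $\omega\wedge\Om^{r-2}$.

If $\alpha$ is primitive, then $\omega^2\wedge\beta=d(\omega\wedge\alpha)=0$, so $\beta$ is primitive. It follows that $\delta\alpha=\iota_\pi(\omega\wedge\beta)=\pm\beta$. Hence $V_\omega=R\,\Om^r$.

The forms $\beta$ that occur make up a space isomorphic to $d\Om^r$. The closed ones among them make up a space of dimension $\dim d\Om^{r-2}+\kappa$. So
$$\dim V_\omega=\dim d\Om^r-\dim d\Om^{r-2}-\kappa,$$
and \eqref{dimB} finishes the proof.
\end{proof}

\subsection{Infinite families}
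For $\lambda\in k^r$, let $S_\lambda$ be the simple Hamiltonian algebra of the form
$$\omega_\lambda=\sum_{i=1}^r\big(1+\lambda_ix_i^{(p-1)}x_{i+r}^{(p-1)}\big)\,dx_i\wedge dx_{i+r}.$$
Its class is $\sum\lambda_iz_i\wedge z_{i+r}$, where $z_i=[x_i^{(p-1)}dx_i]$. The following is a special case of Skryabin's classification \cite{Sk}; we include the short argument.

\begin{lemma}\label{iso}
If $S_\lambda\cong S_\mu$, then the multisets $\{\lambda_i\}$ and $\{\mu_i\}$ agree up to a common nonzero factor.
\end{lemma}
\begin{proof}
By Lemma~\ref{codim}(ii), $L_{(0)}$ is the only restricted subalgebra of codimension $N$ in $L$. So an isomorphism is induced by an automorphism $g$ of $\OO=\Coind k$. An invariant $2$-form is determined by its value at the origin, which is $\s$-invariant. Hence $g\omega_\lambda=a\omega_\mu$ with $a\in k^\times$.

If $g$ acts on $T^*$ by the matrix $A$, then it acts on $H^1(\Om)$ by the Frobenius twist $A^{(p)}$; see \cite[\S1]{Sk}. Let $Q$ be the matrix of $\omega_\lambda(0)$, and let $Q_\lambda$ be that of $[\omega_\lambda]$. Then
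$$A^{(p)}QA^{(p)t}=a^pQ,\qquad A^{(p)}Q_\lambda A^{(p)t}=aQ_\mu.$$
So $Q^{-1}Q_\mu$ is conjugate to $a^{p-1}Q^{-1}Q_\lambda$. The eigenvalues of $Q^{-1}Q_\lambda$ are the $\lambda_i$, each taken twice.
\end{proof}

If all the $\lambda_i$ are nonzero, then $\kappa=0$. If $r=3$, $\lambda_3=0$ and $\lambda_1\lambda_2\ne0$, then the kernel defining $\kappa$ is the primitive part of $\bigwedge^2\langle z_1,z_2,z_4,z_5\rangle$, so $\kappa=5$. By Lemmas~\ref{hamlem}(iii) and \ref{dimV}, for every $t\in k^\times$ we obtain irreducible embeddings
$$S_{(1,t)}\subset\spp_{2p^4-2},\qquad S_{(1,t,0)}\subset\so_{5p^6-10},\qquad S_{(1,t,1)}\subset\so_{5p^6-5}.$$
By case (5) of Theorem~\ref{T2}, the normalisers are maximal. Each normaliser has $S_\lambda$ as its socle. By Lemma~\ref{iso}, each family contains infinitely many isomorphism classes. This proves Theorem~\ref{T3}(ii).

\subsection{The first dimension with infinitely many classes}
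Suppose that $\dim V<2p^4-2$. Cases (1)--(3) of Theorem~\ref{T2} contain finitely many algebras for each $N$. So, as in \S\ref{finA}, we need only consider case (5) with $S$ of the first type.

If $N\ge5$, then $\dim V\ge4p^4$ by Lemma~\ref{deep}(ii). Hence $r=2$, $\un=\uo$ and $V=V_\omega$. By Lemma~\ref{dimV} we have $\kappa>0$. So $[\omega]$ is degenerate, which means that it is zero or decomposable.

A symplectic form of the first type is determined, up to an automorphism of $\OO$, by its value at the origin and its cohomology class \cite{Sk}. The group ${\rm Sp}_4$ has two orbits on the set of planes. Multiplying all the variables by $t$ and $\omega$ by $t^{-2}$ fixes $\omega(0)$ and multiplies $[\omega]$ by $t^{2p-2}$. So at most three algebras $S$ occur. This proves Theorem~\ref{T3}(iii).

\end{document}
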